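# Left-orderable fillings and branched covers of fibred knots in arbitrary 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a hyperbolic fibred knot in any closed oriented 3-manifold, with fractional Dehn twist coefficient $c$. We prove that $p/q$-surgery on $K$ has left-orderable fundamental group whenever some integer lies strictly between $c$ and $q/p$. Apart from an equality case, this extends the main theorem of Boyer and Hu from integer homology spheres to all 3-manifolds, and from slopes $1/q$ to whole intervals of slopes. We also show that every surgery of slope in $(-1,1)$ on a nontrivial fibred knot in $S^3$ has left-orderable fundamental group.

## 1. Introduction

Let $K$ be a fibred knot in a closed, connected, oriented 3-manifold $M$, with fibre $S$, monodromy $h$ and fractional Dehn twist coefficient $c(h)$. We follow the conventions of [BH]. The exterior $X(K)$ has meridian $\mu$ and longitude $\lambda=\partial S$. Its $n$-fold cyclic cover $X_n(K)$, the mapping torus of $h^n$, has meridian $\mu_n$ and longitude $\lambda_n$. The cyclic branched cover is $\Sigma_n(K)=X_n(K)(\mu_n)$.

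A closed 3-manifold is *excellent* if it has a co-oriented taut foliation and a left-orderable fundamental group. For irreducible manifolds, the L-space conjecture predicts that these two properties are equivalent.

### Previous results

Boyer and Hu [BH, Theorem 1.2] proved that if $K$ is hyperbolic and **$M$ is an integer homology sphere**, then $X_n(K)(\mu_n+q\lambda_n)$ is excellent whenever $|nc(h)-q|\ge 1$. Their foliations come from the following theorem, which needs no hypothesis on $M$.

**Roberts' theorem** [R, Theorem 4.7]. *Let $K$ be hyperbolic and let $p\ge1$ and $q$ be coprime. Then $X(K)(p\mu+q\lambda)$ has a co-oriented taut foliation if either some integer lies strictly between $c(h)$ and $q/p$, or $c(h)$ is an integer different from $q/p$.*

If the meridian is chosen so that $|c(h)|\le\frac12$, these are the slopes $p/q$ in $(-\infty,1)$, $(-1,\infty)$ or $(-\infty,\infty)$, according as $c(h)$ is positive, negative or zero.

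Left-orderability has been known only under additional hypotheses.

* The argument of [BH] needs the Euler class of the foliation to vanish. Hu [Hu] determined when this happens for Roberts' foliations and obtained further slopes. She also showed that, for a rational homology solid torus, the slopes admitting a taut foliation transverse to the core with zero Euler class are nowhere dense.
* Boyer, Gordon and Hu [BGH] proved that $\pi_1(\Sigma_n(K))$ is left-orderable for all $n\geq 2$ when $K$ is hyperbolic, $c(h)\ne0$, and $M$ is an integer homology sphere.
* Culler and Dunfield [CD] and Herald and Zhang [HZ] obtained an unspecified interval of slopes around $0$ when the Alexander polynomial has a suitable root on the unit circle.
* Zung [Zu] and Zhao [Zh] obtained explicit intervals when the invariant foliations of the pseudo-Anosov monodromy are orientable. Zung treats monodromies preserving these orientations, and Zhao those reversing them. Together their results cover every slope in Roberts' theorem when the genus is one.

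### New results

We make no assumption on homology, Euler classes, Alexander polynomials or invariant foliations.

**Theorem A.** *Let $K$ be a fibred knot of genus at least two in a closed oriented 3-manifold, with monodromy $h$ of any Nielsen–Thurston type. Let $p\ge1$ and $q$ be coprime, and suppose that some integer lies strictly between $c(h)$ and $q/p$. Then $\pi_1(X(K)(p\mu+q\lambda))$ has a nontrivial left-orderable quotient. If the filling is irreducible, its fundamental group is left-orderable.*

**Theorem B.** *Let $K$ be a hyperbolic fibred knot in any closed oriented 3-manifold. Let $n\ge1$, and let $p\ge1$ and $q$ be coprime. Then $X_n(K)(p\mu_n+q\lambda_n)$ is excellent whenever some integer lies strictly between $nc(h)$ and $q/p$. In particular:*

1. *it is excellent whenever $|nc(h)-q/p|>1$;*
2. *$\Sigma_n(K)$ is excellent whenever $n|c(h)|>1$;*
3. *if $c(h)\notin\mathbb Z$, every filling in Roberts' theorem is excellent.*

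**Corollary C.** *Let $K\subset S^3$ be a nontrivial fibred knot.*

1. *The group $\pi_1(S^3_r(K))$ is left-orderable for every rational $r\in(-1,1)$.*
2. *If $K$ is hyperbolic and $c(h)>0$, then $S^3_r(K)$ is excellent for every rational $r<1$. This applies to every hyperbolic knot with a positive L-space surgery.*

The range in Theorem B(3) cannot be enlarged in general. In genus one with $c(h)=\frac12$, the slopes $p/q\ge1$ give non-left-orderable groups [RS].

One case is not treated here. If $nc(h)\in\mathbb Z$, we say nothing about $0<|nc(h)-q/p|\le1$. In particular, we do not extend the equality case $|nc(h)-q|=1$ of [BH].

### Method

We attach homeomorphisms of $\mathbb R$ to a periodic sequence of arcs in $S$. This is an algebraic form of Roberts' construction from fibres and product disks. As in [Zu], the resulting holonomy is only partially defined, because a point can escape to infinity along a compact path.

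The new observation is that the sequence can be made to return to two fixed disjoint arcs at regular intervals, over arbitrarily many periods. Each return is a barrier that the holonomy cannot cross along a path avoiding that arc. This gives uniform bounds, and an ultraproduct of the partial actions is a genuine action.

Sections 2–5 prove Theorem 2.1 below. Section 6 deduces the results above.

## 2. Arcs in the fibre

Assume that $S$ has genus $g\ge2$. Put $F=\pi_1(S)$ and $\Gamma=\pi_1(X(K))$, with base point on $\partial S$. Give $\operatorname{int}S$ a complete hyperbolic metric of finite area. Identify its universal cover with the upper half-plane $\mathbb H$ so that $\lambda$ acts by $z\mapsto z+1$.

Conjugation by an element of $\Gamma$ is an automorphism of $F$ induced by an orientation-preserving homeomorphism of $S$. The corresponding lifts give Nielsen's orientation-preserving action of $\Gamma$ on $\partial\mathbb H=\mathbb R\cup\{\infty\}$. It extends the action of $F$ and preserves $P=F\cdot\infty$. We let $\Gamma$ act on geodesics and half-planes through its action on $\partial\mathbb H$.

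The peripheral subgroup $\langle\mu,\lambda\rangle$ fixes $\infty$ and acts on $\mathbb R$. Translation number is a homomorphism $\tau$ on this subgroup, with $\tau(\lambda)=1$ and
$$\tau(\mu\lambda^m)=m-c(h). \tag{1}$$
Indeed, the filling along $\mu+m\lambda$ is the open book with monodromy $T_{\partial S}^{-m}h$, whose fractional Dehn twist coefficient is $c(h)-m$. By the translation-number description of this coefficient [BH, §4.2], we have $\tau(\mu\lambda^m)=\pm(c(h)-m)$, with a sign independent of $m$. The condition $\tau(\lambda)=1$ fixes the sign.

**Theorem 2.1.** *Let $\{t,\lambda\}$ be a basis of the peripheral subgroup with $\tau(t)>0$, and let $a,b$ be positive integers. Then $\Gamma$ acts on a totally ordered set by order-preserving bijections so that $t^a\lambda^b$ acts trivially and $\lambda$ does not.*

Fix $t,a,b$ until the end of Section 5. Let $\deg:\Gamma\to\mathbb Z$ be the homomorphism with kernel $F$ and $\deg t=1$. Since $\tau(t)>0$, the map $t$ moves every point of $\mathbb R$ to the right.

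### Steps

For $\xi\in\mathbb R$, let $\ell_\xi$ be the vertical geodesic with *foot* $\xi$. Call $\xi\in P\cap\mathbb R$ *simple* if $\ell_\xi$ projects to an embedded arc $\alpha_\xi$. In that case $W(\xi)=F\cdot\ell_\xi$ is a locally finite family of disjoint geodesics, and the following hold.

* The vertical members of $W(\xi)$ have feet $\xi+\mathbb Z$ and $\xi^*+\mathbb Z$, where $\xi<\xi^*<\xi+1$. These correspond to the two ends of $\alpha_\xi$.
* Every other member is disjoint from its translate by $\lambda$, and so lies in $\{\operatorname{Im}z\le\frac12\}$.
* The points $\xi+1$ and $t\xi$ are simple, with $W(\xi+1)=W(\xi)$ and $W(t\xi)=tW(\xi)$.

A *step* $\xi\to\eta$ is a pair of simple points $\xi<\eta$ such that $\alpha_\xi\cap\alpha_\eta=\emptyset$ and no foot of $W(\xi)\cup W(\eta)$ lies in $(\xi,\eta)$. For a step, neither $\xi^*$ nor $\eta^*-1$ lies in $[\xi,\eta]$. Hence
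$$\xi^*,\ \eta^*\in(\eta,\xi+1). \tag{2}$$
The step is *linked* if $\xi^*<\eta^*$.

The next lemma is a version of a lemma of Honda, Kazez and Matić [HKM, §5]. We prove it by arc surgery in the style of Hatcher [Ha].

**Lemma 2.2.** *Any two simple points $\xi<\eta$ are joined by a finite sequence of steps.*

*Proof.* We induct on the number of transverse intersections of $\alpha_\xi$ and $\alpha_\eta$.

If there are none, both arcs are edges of an ideal triangulation of $\operatorname{int}S$. List the feet of its vertical lifted edges from $\xi$ to $\eta$. Consecutive feet belong to two sides of a triangle. These sides project to different arcs, because a triangulation of a once-punctured surface has no self-folded triangles. So consecutive feet form steps.

Otherwise, let $\xi'$ be the left endpoint of the highest geodesic of $W(\xi)$ crossing $\ell_\eta$. That geodesic does not cross $\ell_\xi$, so $\xi\le\xi'<\eta$. The projection of $\ell_{\xi'}$ is properly homotopic to the arc that follows $\alpha_\eta$ to its first intersection with $\alpha_\xi$ and then follows $\alpha_\xi$ to one of its ends. This arc is embedded and can be pushed off $\alpha_\xi$. It can also be perturbed to meet $\alpha_\eta$ fewer times than $\alpha_\xi$ does.

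Geodesics minimise intersections. So $\xi'$ is simple, $\alpha_{\xi'}$ does not cross $\alpha_\xi$, and $\alpha_{\xi'}$ crosses $\alpha_\eta$ fewer times than $\alpha_\xi$ does. Join $\xi$ to $\xi'$ by the first case, and $\xi'$ to $\eta$ by induction. ∎

### Ladders

**Lemma 2.3.** *Let $\Xi$ be a finite nonempty set of simple points. There exist an integer $k\ge2$, a strictly increasing sequence $(\xi_i)_{i\in\mathbb Z}$ of simple points, and $F$-invariant families $W_i$ of disjoint geodesics, with the following properties.*

(a) *$\xi_{i+k}=t\xi_i$, $W_{i+k}=tW_i$, and $0\le\xi_0<t(0)$.*

(b) *$W_i=W(\xi_i)$ for $i\notin k\mathbb Z$, and every point of $\Xi$ equals $\xi_i$ for some $i\notin k\mathbb Z$.*

(c) *$W_0=W(\xi_0)\cup W(\eta_0)$ for a simple point $\eta_0$ with $\xi_0<\eta_0<\xi_0^*<\eta_0^*<\xi_1$.*

(d) *Every geodesic of $W_i$ is disjoint from every geodesic of $W_{i+1}$.*

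(e) *Call the feet of $W_i$ in $[\xi_i,\xi_i+1)$ principal. For $i\notin k\mathbb Z$ call $\xi_i^*$ late, and call all other principal feet early. Then the principal feet of $W_i$ and $W_{i+1}$ all lie in $[\xi_i,\xi_i+1)$. They occur in this order: the early feet of $W_i$, the early feet of $W_{i+1}$, the late feet.*

We call these data a *ladder through $\Xi$*.

*Proof.* Fix $\xi\in\Xi$. The set $\bigcup_n t^n\Xi$ meets $[\xi,t\xi]$ in finitely many points. Join consecutive ones by Lemma 2.2 and translate by the powers of $t$. This gives a $t$-invariant bi-infinite sequence of steps passing through $\Xi$.

Some step is linked. Otherwise the starred points would decrease along the sequence, and so would bound the sequence above. That contradicts $t$-invariance.

Let $\xi\to\eta$ now denote a linked step. The ends of $\alpha_\xi$ and $\alpha_\eta$ alternate around $\partial S$. Cutting $S$ along these arcs therefore leaves a connected surface of genus $g-1\ge1$. In it, choose two disjoint arcs whose four endpoints alternate and lie on the segment of $\partial S$ corresponding to $(\xi,\eta)$.

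The four arcs are independent in $H_1(S,\partial S)$, so they are essential and pairwise non-isotopic. Straightening them preserves their disjointness and the cyclic order of their ends. The two new arcs thus have feet
$$\xi<\xi_0<\eta_0<\xi_0^*<\eta_0^*<\eta .$$

Insert the point $\xi_0$, with the family $W(\xi_0)\cup W(\eta_0)$, between $\xi$ and $\eta$. Insert its $t$-translates in the translated steps. Number the resulting sequence so that the inserted point lying in $[0,t(0))$ has index $0$. Properties (a)–(d) hold by construction. Property (e) follows from (2) and the displayed inequalities. ∎

## 3. Holonomy

Fix a ladder and put $T(v)=v+k$ for $v\in\mathbb R$.

A *wall of level $i$* is a pair $(i,\ell)$ with $\ell\in W_i$. The group $\Gamma$ acts on walls by
$$\gamma(i,\ell)=(i+k\deg\gamma,\ \gamma\ell).$$
This action is free, because no nontrivial element of $F$ preserves a geodesic with endpoints in $P$.

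A *labelling* assigns a homeomorphism of $\mathbb R$ to each wall and each direction of crossing it, subject to three rules.

* A label of level $i$ is the identity outside $(i-1,i+1)$.
* Opposite directions have inverse labels.
* Applying $\gamma\in\Gamma$ changes a label $f$ to $T^{\deg\gamma}fT^{-\deg\gamma}$.

Labels whose levels differ by at least two commute.

Since the action on walls is free, a labelling amounts to an arbitrary choice of the following left-to-right labels, with the required supports:
$$f_i\ \text{ for }(i,\ell_{\xi_i}),\ 0<i<k;\qquad u\ \text{ for }(0,\ell_{\xi_0});\qquad u'\ \text{ for }(0,\ell_{\eta_0}).$$
The element of $F$ taking $\ell_\xi$ to $\ell_{\xi^*}$ sends $\xi$ to $\infty$, and so takes the left side to the right side. The left-to-right labels at $\xi_i^*,\xi_0^*,\eta_0^*$ are therefore $f_i^{-1},u^{-1},u'^{-1}$.

A *position* is a choice of one open side of every wall such that, for each $i$, the chosen sides of levels $i$ and $i+1$ have a common point. A point of $\mathbb H$ lying on no wall defines a position. The group $\Gamma$ acts on positions. Indeed, by (d), the surface homeomorphism inducing a given element can be chosen to take the arcs of levels $i$ and $i+1$ to geodesic arcs.

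A *window* $\Omega$ is a finite interval of at least two integers. An *$\Omega$-position* is defined like a position, using only the levels in $\Omega$.

Let $x,y$ be $\Omega$-positions. A wall *separates* them if they choose different sides of it. For $i,i+1\in\Omega$, the separating walls of these two levels are finite in number and pairwise disjoint. They are linearly ordered by inclusion of the sides chosen by $x$. This is the order in which a geodesic segment between representing points crosses them.

Call a list of all the separating walls *admissible* if it induces this order for every $i$. Admissible lists exist: add one level at a time, using the fact that two finite linear orders that agree on their overlap have a common extension. Any two admissible lists differ by swaps of neighbours whose levels differ by at least two. We may therefore define
$$H_\Omega(x,y)=\text{the composite of the labels along an admissible list}.$$
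Here each wall is crossed from the side of $x$ to the side of $y$, and the first wall acts first.

**Lemma 3.1.** *For positions $x,y,z$ and $\gamma\in\Gamma$ of degree $n$,*
$$H_\Omega(y,z)H_\Omega(x,y)=H_\Omega(x,z),\qquad H_{\Omega+nk}(\gamma x,\gamma y)=T^nH_\Omega(x,y)T^{-n}.$$

*Proof.* The second identity follows from the definition. Reversing a list shows that $H_\Omega(y,x)=H_\Omega(x,y)^{-1}$.

We prove the first identity for $\Omega$-positions. Switching sides one wall at a time along an admissible list from $y$ to $z$ produces $\Omega$-positions. This is because, at any two consecutive levels, the intermediate choices are represented by points of a geodesic segment. So we may assume that a single wall $w$ separates $y$ from $z$.

After exchanging $y$ and $z$ if necessary, $w$ does not separate $x$ from $y$. An admissible list from $x$ to $y$, followed by $w$, is then an admissible list from $x$ to $z$. ∎

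For positions $x,y$, define a partial map $H(x,y)$ of $\mathbb R$ by
$$H(x,y)(v)=v'\iff H_\Omega(x,y)(v)=v'\ \text{ for all sufficiently large windows }\Omega .$$
It is strictly increasing on its domain, and its inverse is $H(y,x)$. Writing $\subset$ for "is a restriction of", Lemma 3.1 gives
$$H(y,z)H(x,y)\subset H(x,z),\qquad H(\gamma x,\gamma y)=T^{\deg\gamma}H(x,y)T^{-\deg\gamma}. \tag{3}$$

Fix $\zeta\in\mathbb R\setminus P$, independently of the ladder. Let $x_0$ be the position of the point $\zeta+\sqrt{-1}$, and put
$$\rho(\gamma)=H(\gamma x_0,x_0)\,T^{\deg\gamma}.$$
By (3), these partial maps satisfy
$$\rho(1)=\mathrm{id},\qquad \rho(\gamma)\rho(\gamma')\subset\rho(\gamma\gamma'). \tag{4}$$

## 4. The filling relation

**Proposition 4.1.** *Every ladder has a labelling for which $\rho(t^a\lambda^b)$ is the identity of $\mathbb R$ and $\rho(\lambda)(v)<v$ wherever it is defined.*

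*Proof.* **Step 1: a position fixed by $t$.** Define $o$ as follows. For a non-vertical wall, choose the side whose closure contains $\infty$. For a vertical wall of level $i$ with foot $\eta$, choose the left side if $\eta\ge\xi_i$ and the right side otherwise.

By (e), $W_{i+1}$ has no foot in $[\xi_i,\xi_{i+1})$. So at levels $i$ and $i+1$ these choices are represented by $\xi_i-\varepsilon+\sqrt{-1}$, for small $\varepsilon>0$. Hence $o$ is a position. By (a), $to=o$.

The walls separating $o$ from $\lambda o$ are the vertical walls with principal feet, each crossed from left to right. Arrange them in an infinite list $\Lambda$:

* first all the early walls, in the order of their feet;
* then all the late walls, taken block by block in increasing order of $n$, where block $n$ consists of the levels $nk<i<(n+1)k$. Within a block use the order of the feet, breaking ties arbitrarily.

Late walls in different blocks have non-adjacent levels. So by (e), on any two consecutive levels $\Lambda$ induces the order of the feet. Its restriction to every window is therefore admissible.

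The early walls of levels $0,\dots,k-1$ contribute $Qe$, where
$$Q=f_{k-1}\cdots f_1,\qquad e=u'^{-1}u^{-1}u'u .$$
The late walls of block $0$ contribute a homeomorphism supported in $[0,k]$ that depends only on the $f_i$. Let $B$ be the homeomorphism that agrees with it on $[0,k]$ and commutes with $T$.

**Step 2: choosing the labels.** Choose the $f_i$ with $f_i(i-\frac12)=i+\frac12$. Then $Q$ is supported in $[0,k]$ and $Q(\frac12)=k-\frac12$. Hence
$$s:=Q(1)-k\in(-1,0).$$

Choose a homeomorphism $R$ commuting with $T$ such that
$$R^b=T^a,\qquad R(v)>v\ \text{ for all }v,\qquad R(1)\ge k .$$
If $a\ge b$, translation by $ka/b$ works. If $a<b$, conjugate this translation by a homeomorphism that commutes with $T$, fixes $1$, and sends $1+ka/b$ to $k$.

Put $A=B^{-1}R$. It commutes with $T$, and $A(1)\ge k$ because $B(k)=k$. Define
$$G=\begin{cases}\mathrm{id}&\text{on }(-\infty,-1],\\ AT^{-1}Q^{-1}T&\text{on }[s,0],\\ A&\text{on }[0,\infty).\end{cases}$$
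The last two formulas agree at $0$, and $G(s)=A(1)-k\ge0>-1$. Affine interpolation on $[-1,s]$ therefore makes $G$ an increasing homeomorphism of $\mathbb R$. Put $G_n=T^nGT^{-n}$.

We claim that $e_0=Q^{-1}G_1^{-1}G$ is the identity outside $(-1,1)$.

* If $v\le-1$, all three factors fix $v$.
* If $1\le v\le k$, then $T^{-1}Q(v)\in[s,0]$, so $G_1Q(v)=TAT^{-1}(v)=A(v)=G(v)$.
* If $v\ge k$, then $G_1Q(v)=G_1(v)=A(v)=G(v)$.

We now use the classical fact that every increasing homeomorphism of an interval is a commutator. Choose $u'$ supported in $[-1,1]$ with $u'(v)>\max\{v,e_0^{-1}(v)\}$ on $(-1,1)$. Both $u'$ and $u'e_0$ move every point of $(-1,1)$ up, so they are conjugate. Thus $u'e_0=u^{-1}u'u$ for some $u$ supported in $[-1,1]$. With these labels $e=e_0$, that is,
$$Qe=G_1^{-1}G_0. \tag{5}$$

**Step 3: holonomy along $\Lambda$.** Say that a sublist of $\Lambda$ *converges to* a homeomorphism $\Phi$ of $\mathbb R$ if, on each compact set, the composite of its labels with levels in $\Omega$ equals $\Phi$ for all large $\Omega$.

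By (5), the early walls with levels in $[mk,nk)$ contribute the telescoping product $G_n^{-1}G_m$. Now $G_m=A$ on $[mk,\infty)$, and $G_n=\mathrm{id}$ on $(-\infty,nk-1]$. Labels from incomplete periods at the ends of a large window are supported far from any given compact set. So the early part of $\Lambda$ converges to $A$. In the same way, the early walls of negative level converge to $G^{-1}A$.

The late blocks have supports with disjoint interiors. Hence the late part converges to $B$, and each of its initial segments converges to a homeomorphism. In particular,
$$H(o,\lambda o)=BA=R. \tag{6}$$

Now take an initial segment of $\Lambda$ ending at some wall. If that wall is early, the segment differs from the list of early walls of negative level by finitely many final terms. If it is late, the segment is the early part followed by an initial segment of the late part. In both cases it converges to a homeomorphism. Crossing its walls therefore turns $o$ into a position $y$ for which $H(o,y)$ is a homeomorphism of $\mathbb R$. By (3) and (6),
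$$H(\lambda^my,o)=R^{-m}H(o,y)^{-1}\qquad(m\in\mathbb Z), \tag{7}$$
and this map is defined everywhere.

**Step 4: returning to $x_0$.** We show that $D=H(x_0,o)$ is defined on all of $\mathbb R$. Let $v\in[i,i+1]$, and choose $m\in\mathbb Z$ with $\zeta-m\in(\xi_i,\xi_i+1)$.

On levels $i$ and $i+1$, the list $\Lambda$ follows the order of the feet. So on these levels $\lambda^{-m}x_0$ agrees with one of the positions $y$ of Step 3. Labels of all other levels fix $v$. Hence $H(x_0,\lambda^my)(v)=v$, and $D(v)$ is defined by (3) and (7).

Let $\gamma=t^a\lambda^b$. Then $\gamma o=\lambda^bo$, so (3) and (6) give
$$H(\gamma x_0,o)=H(\gamma o,o)\,H(\gamma x_0,\gamma o)=R^{-b}T^aDT^{-a}=DT^{-a}.$$
Therefore
$$\rho(\gamma)\supset H(o,x_0)H(\gamma x_0,o)T^a=D^{-1}D=\mathrm{id}_{\mathbb R}.$$

Similarly $H(\lambda x_0,o)=R^{-1}D$. If $\rho(\lambda)(v)=v'$, then $D(v')=R^{-1}D(v)<D(v)$, and so $v'<v$. ∎

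## 5. Barriers and the limit action

Fix simple points $\beta,\beta'$ whose arcs are disjoint. For each $N\ge1$, choose a ladder through
$$\Xi_N=\{\beta+m,\ \beta'+m:\ m\in\mathbb Z,\ |m|\le N\},$$
and label it by Proposition 4.1. Write $k_N$, $H_N$, $\rho_N$ for the resulting objects.

Call a point of $\mathbb H$ *generic* if it lies on no geodesic of any $W(\xi)$. Generic points are dense, and each defines a position for every ladder.

**Lemma 5.1.** *For generic points $y,z$ there is a constant $C$ with the following property. For every $L>0$ and all sufficiently large $N$, the map $H_N(y,z)$ is defined on $[-Lk_N,Lk_N]$ and moves each point of this interval by at most $Ck_N$.*

*Proof.* By (3), if the statement holds for $(y,y')$ and $(y',z)$, then it holds for $(y,z)$ with the sum of the two constants.

The geodesics of $W(\beta)\cup W(\beta')$ are disjoint and locally finite. So $y$ and $z$ are joined by a finite sequence of generic points in which consecutive points are separated by at most one of these geodesics. We may therefore assume that one of the two families, say $W(\beta)$, contains no geodesic separating $y$ from $z$.

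Since $\tau(t)>0$, there is an integer $E\ge1$ with $t^E(\xi)\ge\xi+1$ for all $\xi\in\mathbb R$. We show that $C=E+1$ works.

Fix $L$, consider the $N$-th ladder, and write $k=k_N$. By (a), for every integer $n$ the interval $[\xi_{nk},\xi_{(n+E)k}]$ has length at least one and lies in $[t^n(0),t^{n+E+1}(0)]$. The latter interval does not depend on $N$. So for large $N$ and all $|n|\le L+E+1$, the former interval contains a point $\beta+m$ with $|m|\le N$. By (b), this point is $\xi_i$ for some level $i$ with
$$nk<i<(n+E)k,\qquad W_i=W(\beta+m)=W(\beta).$$

Let $|v|\le Lk$. Taking $n=\lfloor v/k\rfloor-E$ and $n=\lceil v/k\rceil$, we obtain levels $i<v<j$, both within $(E+1)k$ of $v$, with $W_i=W_j=W(\beta)$.

No wall of level $i$ or $j$ separates $y$ from $z$. Every label occurring in $H_\Omega(y,z)$ therefore fixes the points $i$ and $j$, and so preserves $[i,j]$. Labels with levels outside $[i,j]$ are the identity on $[i,j]$. Thus $H_\Omega(y,z)(v)$ lies in $[i,j]$ and is the same for all windows containing $i$ and $j$. ∎

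*Proof of Theorem 2.1.* Write $\gamma\in\Gamma$ as $\sigma t^n$ with $\sigma\in F$.

For every wall, $x_0$ chooses the side of $\infty$ if the wall is not vertical, and the side of $\zeta$ if it is. So for every ladder, $\gamma x_0$ is the position of the generic point $\sigma(t^n\zeta+\sqrt{-1})$. This point does not depend on $N$.

Rescale by setting
$$\bar\rho_N(\gamma)(v)=k_N^{-1}\rho_N(\gamma)(k_Nv).$$
By Lemma 5.1, on any given bounded set and for all large $N$, the map $\bar\rho_N(\gamma)$ is defined and moves points by at most a constant depending only on $\gamma$.

Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. Let $Y$ be the set of bounded real sequences, where two sequences are identified if they agree on a set belonging to $\omega$. It is totally ordered by
$$[v_N]<[v_N']\iff\{N:v_N<v_N'\}\in\omega .$$
Define
$$\gamma\cdot[v_N]=[\bar\rho_N(\gamma)(v_N)].$$
The sequence on the right is defined for all but finitely many $N$ and is bounded, so it determines an element of $Y$. By (4) this is an action of $\Gamma$. It preserves order because each $\bar\rho_N(\gamma)$ is strictly increasing.

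By Proposition 4.1, $t^a\lambda^b$ acts trivially and $\lambda$ moves every element of $Y$ strictly down. ∎

## 6. Proofs of the main results

*Proof of Theorem A.* Let $m$ be an integer strictly between $c(h)$ and $q/p$.

* If $c(h)<m<q/p$, put $t=\mu\lambda^m$. Then $\mu^p\lambda^q=t^p\lambda^{q-pm}$.
* If $q/p<m<c(h)$, put $t=(\mu\lambda^m)^{-1}$. Then $(\mu^p\lambda^q)^{-1}=t^p\lambda^{pm-q}$.

In both cases $\tau(t)>0$ by (1), and both exponents on the right are positive. By Theorem 2.1, the group $\Gamma/\langle\!\langle\mu^p\lambda^q\rangle\!\rangle$ acts nontrivially on a totally ordered set, preserving the order.

Any nontrivial group of order-preserving bijections of a totally ordered set is left-orderable: well-order the set, and compare two elements at the first point where they differ. This gives the required quotient.

The last assertion follows from [BRW, Theorem 1.1]. That theorem says that the fundamental group of a compact, orientable, irreducible 3-manifold is left-orderable if it has a nontrivial left-orderable quotient. ∎

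*Proof of Theorem B.* The lift of $K$ to $\Sigma_n(K)$ is a hyperbolic fibred knot with exterior $X_n(K)$ and monodromy $h^n$. Since $c(h^n)=nc(h)$, we may assume that $n=1$.

By Roberts' theorem the filling has a co-oriented taut foliation. It is therefore either irreducible or $S^2\times S^1$, whose fundamental group is left-orderable. In genus at least two, Theorem A completes the proof.

In genus one, the invariant foliations are orientable and $c(h)\in\frac12\mathbb Z$. If $c(h)\in\mathbb Z$, the monodromy preserves their orientations, and [Zu, Theorem 1.1] gives left-orderability for all $q/p\ne c(h)$. Otherwise it reverses them. After normalising $c(h)=\frac12$, the main theorem of [Zh] gives left-orderability for all $p/q\in(-\infty,1)$.

Statements (1) and (2) follow because an open interval of length greater than one contains an integer. Statement (3) is immediate. ∎

*Proof of Corollary C.* The $0$-surgery is a bundle over the circle with closed fibre of positive genus, so it is excellent by [BRW]. Let $r=p/q\neq0$ with $p\ge1$. Every fibred knot in $S^3$ has $|c(h)|\le\frac12$ [KR, §4].

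(1) If $|r|<1$, then $1$ or $-1$ lies strictly between $c(h)$ and $q/p$. The surgery is not integral, so it is irreducible [GL]. In genus at least two, apply Theorem A. The genus one fibred knots are the figure-eight knot and the trefoils. The first is covered by Theorem B. For the trefoils these surgeries are Seifert fibred and are not L-spaces, so their groups are left-orderable by [BGW].

(2) If $r<0$, then $q/p<0<c(h)$. If $0<r<1$, then $c(h)<1<q/p$. Theorem B applies in both cases. Finally, a knot with a positive L-space surgery is fibred [Ni] and supports the tight contact structure [He]. If it is hyperbolic, then $c(h)>0$ by [HKM]. ∎
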